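\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{prop}[theorem]{\sc Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NN}{\mathcal N}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline v}
\newcommand{\uv}{\underline v}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Reaction--diffusion equations with arbitrary reaction in 1d]{Spreading speeds and stochastic homogenization of\\ reaction--diffusion equations with arbitrary reaction in 1d}
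\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equation $\partial_t u=a(x,\omega)\partial^2_{xx}u+f(x,u,\omega)$ has a deterministic spreading speed in every stationary ergodic medium, for every Lipschitz reaction that is uniformly $C^1$ in $u$ and vanishes at $u=0$ and $u=1$. No sign, shape or mixing condition is imposed, and fronts are allowed to be pinned. When the speed is positive, it is the speed of a random traveling wave. Homogenization follows for bistable, ignition and monostable reactions, with no uniform lower bound on the rate of propagation. For general $f$, only the leading front need have a speed: we construct a medium with independent cells in which homogenization fails behind it.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the long time behavior of solutions $0\le u\le 1$ of a reaction--diffusion equation of the form
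\begin{equation}\label{eq}
\partial_t u=a(x,\omega)\partial^2_{xx}u+f(x,u,\omega)\qquad\hbox{in $(0,+\infty)\times\R$,}
\end{equation}
or, equivalently, with the limit as $\eps\to0^+$ of $u^\eps(t,x):=u(t/\eps,x/\eps)$. The diffusion coefficient $a$ and the reaction $f$ are stationary and ergodic in $x$, and $f$ vanishes at $u=0$ and $u=1$. Apart from regularity, nothing else is asked of $f$. It can change sign any number of times, it can be of different types in different regions, and it can stop a front forever or for arbitrarily long times. We prove that the state $0$ is nevertheless invaded at a deterministic speed $c^*\ge0$. We deduce homogenization for the classical types of reaction, and we show that homogenization can fail for general ones. Precise statements are in Section \ref{sec:result}.\smallskip

In periodic media, spreading speeds exist for general reactions \cite{W}, and front-like solutions are described by a terrace, that is, a stack of pulsating fronts \cite{DGM}. See \cite{FZ} for the bistable case and \cite{Xin} for a survey. These results depend on the compactness of the period cell.

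In random media, the theory has been developed one class of reactions at a time. For KPP reactions, the speed is determined by the linearization at $0$ and goes back to G\"artner and Freidlin \cite{GF}, see also \cite{BN}. For ignition reactions it was obtained by Nolen and Ryzhik \cite{NR}. Zlato\v s treated wider classes of ignition reactions in \cite{Z13}, and mixed bistable--ignition reactions satisfying a quantitative hypothesis in \cite{Z17}. Lin and Zlato\v s \cite{LZ} developed a homogenization theory in higher dimension, which applies to general equations provided solutions spread at a uniformly positive rate and have transition zones of sublinear width.

Outside the KPP class, these results rest on the fact that a front crosses any stretch of the medium in a controlled time. This is lost for a general $f$, and already for bistable ones. An obstacle may be on the verge of pinning the front, so that an arbitrarily small perturbation turns a finite crossing time into an infinite one. Moreover, the front may leave behind metastable regions with unbounded lifetimes. The work closest to ours is that of Nadin \cite{Nad}, who constructed steepest entire solutions for general heterogeneous reactions and used their uniqueness to produce random traveling waves, a notion studied in \cite{Shen,NR}. To our knowledge, it has remained open whether solutions of the Cauchy problem have a speed in this generality.\smallskip

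Our plan has parallels with Davini's proof \cite{D} of homogenization for a class of quasiconvex viscous Hamilton--Jacobi equations in 1d, which builds on \cite{DK,Y}. There, correctors are singled out in each frozen environment by a one-dimensional monotonicity argument. Uniqueness then makes their derivatives stationary and measurable, so that the ergodic theorem applies. The slopes that correctors do not reach are handled by gluing two of them across a well chosen stretch, at the price of a small error.

Here the role of the corrector is taken by the arrival time of a steepest entire solution. This solution has the wrong behavior both far ahead of the front and far behind it, so it has to be glued twice. Ahead, we glue it to a corrector of the Hamilton--Jacobi equation that governs $\log u$ near the state $0$. Behind, we glue it to a solution with a smaller boundary value. Both operations take place at a small macroscopic distance from the front, where the errors are exponentially small, and these errors are paid for by slowing the front down. Since nothing is modified near the front, the obstacles never have to be analyzed.\smallskip

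Section \ref{sec:start} contains the assumptions, the main results and a reduction to half-line problems. Deterministic tools are collected in Section \ref{sec:det}. In Section \ref{sec:waves} we construct the correctors, the wave and the speed. In Section \ref{sec:hom} we pass to general initial data and prove homogenization. The counterexample is in Section \ref{sec:counter}.

\section{Getting started}\label{sec:start}

\subsection{Assumptions and statement of the main results}\label{sec:result}

Let $(\tau_x)_{x\in\R}$ be a measurable, measure preserving and ergodic group of transformations of a probability space $(\Omega,\mathcal F,\P)$. A measurable function $g$ on $\R\times\Omega$ is {\em stationary} if $g(x+y,\omega)=g(x,\tau_y\omega)$. We assume that $a$ and $f(\cdot,u,\cdot)$, for $u\in[0,1]$, are stationary, and that there are constants $a_0,\kappa>0$ and a continuity modulus $\varpi$ such that, for every $\omega$:
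\begin{itemize}
\item[(A)] $a(\cdot,\omega):\R\to[a_0,1]$ is $\kappa$--Lipschitz;\smallskip
\item[(F)] $f(\cdot,\cdot,\omega):\R\times[0,1]\to\R$ is $\kappa$--Lipschitz, vanishes at $u=0$ and $u=1$, and is differentiable in $u$, with $|\partial_uf(x,u,\omega)-\partial_uf(x,v,\omega)|\le\varpi(|u-v|)$.
\end{itemize}
We usually omit $\omega$. All solutions take values in $[0,1]$. A solution on $\R\times\R$ is called {\em entire}, and a time-independent one is called a {\em steady state}. An initial datum is {\em front-like} if it equals $1$ near $-\infty$ and $0$ near $+\infty$.

Our main result is the following.

\begin{theorem}\label{thm:main}
Assume (A) and (F). There is a constant $c^*\in[0,+\infty)$ such that, almost surely, the following holds for every solution $u$ of \eqref{eq}.
\begin{itemize}
\item[(i)] If $u(0,\cdot)$ vanishes near $+\infty$, then $\ \lim_{t\to+\infty}\sup_{x\ge ct}u(t,x)=0\ $ for every $c>c^*$.
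\end{itemize}
If $c^*>0$, there is a stationary steady state $0<p\le1$ with the following properties.
\begin{itemize}
\item[(ii)] If $\ \liminf_{t\to+\infty}u(t,y)\ge p(y)$ for some $y$, then
\[
\lim_{t\to+\infty}\frac1t\int_0^{ct}\big(p(x)-u(t,x)\big)^+dx=0\qquad\hbox{for every $c\in(0,c^*)$.}
\]
This applies whenever $u(0,\cdot)=1$ near $-\infty$, and whenever $u(t,y)\to1$ for some $y$.\smallskip
\item[(iii)] There are a random entire solution $U$, increasing from $0$ to $p$ as $t$ goes from $-\infty$ to $+\infty$, and a random function $\sigma$ such that
\begin{equation}\label{wave}
U(t+\sigma(y,\omega),x+y,\omega)=U(t,x,\tau_y\omega),\qquad\lim_{y\to\pm\infty}\frac{\sigma(y,\omega)}{y}=\frac1{c^*}.
\end{equation}
\end{itemize}
\end{theorem}

In particular, if $c^*>0$ and $u$ meets the conditions in (i) and (ii), then
\[
\lim_{t\to+\infty}\frac1t\,\sup\{x:\,u(t,x)\ge\delta\}=c^*\qquad\hbox{for every $0<\delta<\sup p$.}
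\]
Some condition is needed in (ii), since small data may die out.

Homogenization follows once intermediate states $p$ are ruled out. For a bounded interval $I$ and a bounded function $Q$, we denote by
\[
\Lambda(I,Q):=\max\Big\{\int_I\Big(\frac{Q\zeta^2}{a}-(\zeta')^2\Big)dx\ :\ \zeta\in H^1_0(I),\ \int_I\frac{\zeta^2}{a}\,dx=1\Big\}
\]
the principal Dirichlet eigenvalue of $a\partial^2_{xx}+Q$ in $I$. We consider two alternative conditions.
\begin{itemize}
\item[(B)] Every stationary steady state $0<q<1$ is linearly unstable: almost surely, $\Lambda(I,\partial_uf(\cdot,q))>0$ for some $I$.\smallskip
\item[(T)] There is $\theta\in[0,1)$ such that $f\le0$ for $u\le\theta$, $f\ge0$ for $u\ge\theta$, and $\P(f(0,u)>0)>0$ for every $u\in(\theta,1)$. Moreover, either $f=0$ for $u\le\theta$, or $\P(f(0,u)<0)>0$ for every $u\in(0,\theta)$.
\end{itemize}
Condition (B) is the analogue of the notion of bistability used in periodic media, cf.\ \cite{FZ}. Condition (T) covers $f=g(x,\omega)f_0(u)$ with $f_0$ of bistable, ignition or monostable type and with any $g\ge0$, $g\not\equiv0$. The function $g$ may vanish on arbitrarily long intervals.

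\begin{theorem}\label{thm:hom}
Assume (A), (F), and either (B) or (T). There are constants $\bar c\in\R$ and $c_\pm\ge0$ such that, almost surely, the following limits hold in $L^1_{loc}(\R)$ as $\eps\to0^+$, for every $t>0$:
\begin{itemize}
\item[(i)] $u^\eps(t,\cdot)\to\1_{(-\infty,\bar ct)}$ if $u(0,\cdot)$ is front-like;
\item[(ii)] $u^\eps(t,\cdot)\to\1_{(-c_-t,c_+t)}$ if $u(0,\cdot)$ has compact support and $\lim_{s\to+\infty}u(s,y)=1$ for some $y$.
\end{itemize}
\end{theorem}

By analogy with the periodic case, one may expect that for general $f$ all the fronts of a terrace have a speed. This is false.

\begin{theorem}\label{thm:counter}
Let $a\equiv1$. There are a reaction $f$ satisfying (F), which is a local function of a randomly shifted i.i.d.\ sequence, a constant $c>0$, and deterministic sequences $t_k,s_k\to+\infty$, such that the solution with $u(0,\cdot)=\1_{(-\infty,0]}$ almost surely satisfies
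\[
\limsup_{k}u(t_kt,t_kx)\le\frac12,\qquad\liminf_ku(s_kt,s_kx)\ge\frac58\qquad\hbox{for all $\ 0<x<ct\le c$.}
\]
In particular, $u^\eps$ has no weak limit, either almost surely or in law.
\end{theorem}

\subsection{A reduction and outline of the proof}

For $y\in\R$ and $b\in(0,1]$, let $v^{y,b}$ be the solution in $(0,+\infty)\times(y,+\infty)$ with zero initial datum and boundary value $b$ at $x=y$. We set $\ov^y:=v^{y,1}$ and, once $p$ is available, $\uv^y:=v^{y,p(y)}$. We write $u^y$ for the solution on the whole line with initial datum $\1_{(-\infty,y]}$.

\begin{theorem}\label{thm:half}
There is a constant $c^*\in[0,+\infty)$ such that, almost surely, for every $y$:
\begin{itemize}
\item[(a)] $\sup_{x\ge ct}\ov^y(t,x)\to0$ as $t\to+\infty$, for every $c>c^*$.
\end{itemize}
If $c^*>0$, there are $p,U,\sigma$ as in Theorem \ref{thm:main}--(iii) such that, almost surely, for every $y$:
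\begin{itemize}
\item[(b)] for every $\lambda\in(0,1)$ and all large $t$, we have $\uv^y(t,\cdot)\ge U(\lambda t,\cdot)$ on $[y,\lambda c^*t]$;
\item[(c)] $\liminf_{t\to+\infty}u^y(t,x)\ge p(x)$ for every $x$.
\end{itemize}
\end{theorem}

\begin{prop}\label{prop:robust}
Let $c^*>0$. Almost surely, for every $y\in\R$ and $c\in(0,c^*)$ there is $b<p(y)$ such that $\ t^{-1}\int_y^{ct}\big(p(x)-v^{y,b}(t,x)\big)dx\to0\ $ as $t\to+\infty$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $u(0,\cdot)=0$ on $(y,+\infty)$, then $u\le\ov^y$ there, and (i) follows from (a). If $\liminf_tu(t,y)\ge p(y)>b$, then $u(t_0+t,\cdot)\ge v^{y,b}(t,\cdot)$ for some $t_0$ and all $t>0$. Hence (ii) follows from Proposition \ref{prop:robust}, and its last sentence from (c). Item (iii) is part of Theorem \ref{thm:half}.
\end{proof}

The proof of Theorem \ref{thm:half} depends on the linear stability of the state $0$. If $0$ is unstable, the unstable regions yield an integrable bound on crossing times, and the ergodic theorem applies directly to $\ov^y$. If $0$ is not unstable, no such bound is available. We then define $c^*$ as an upper speed, extract the wave $U$ at moments when the front has been fast throughout its past, and cut off the tail of $U$ with a corrector. Proposition \ref{prop:robust} rests on a different fact: a solution that increases in time can be linearly unstable on a given interval only for a bounded amount of time, apart from an initial phase.

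\section{Deterministic reaction--diffusion equations}\label{sec:det}

In this section the environment is frozen. We set $\NN[w]:=\partial_tw-a\partial^2_{xx}w-f(x,w)$ and recall some classical facts.

By interior Schauder estimates, $\partial_tu$, $\partial_xu$ and $\partial^2_{xx}u$ are bounded by a universal constant at unit distance from the parabolic boundary. Families of solutions are locally precompact, and their limits are solutions, also when the coefficients converge locally uniformly.

We use the comparison principle in the following form, on possibly unbounded domains. If $u$ is a solution, $w\le1$, $w\le u$ on the parabolic boundary, and $\NN[w]\le0$ wherever $w>u$, then $w\le u$. By comparison and the strong maximum principle,
\begin{equation}\label{finite}
\partial_tv^{y,b}>0\qquad\hbox{and}\qquad0<v^{y,b}(t,x)\le e^{(\kappa+1)t-(x-y)}\qquad\hbox{for $t>0$, $x>y$.}
\end{equation}
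Both $\ov^y$ and $\uv^y$ are nondecreasing in $y$.

Next, let $z\ge0$ solve $\partial_tz=a\partial^2_{xx}z+Qz$, with $|Q|\le\kappa$, in $(s-1,t]\times J$, where the interval $J$ contains the unit neighborhoods of $x$ and $x'$. If $t-s\ge1$, Harnack's inequality \cite{AS} gives
\begin{equation}\label{harnack}
z(t,x)\ge z(s,x')\exp\Big(-C(t-s)-C\,\frac{|x-x'|^2}{t-s}\Big).
\end{equation}
This applies to any solution $u$. When $\partial_tu\ge0$, it also applies to $\partial_tu$, which solves the linear equation with $Q=\partial_uf(x,u)$.

Finally, we say that $\phi$ is {\em steeper} than $\tilde\phi$ if there are no points $x_1<x_2$ with $\phi(x_1)<\tilde\phi(x_1)$ and $\phi(x_2)>\tilde\phi(x_2)$. This relation passes to pointwise limits. By Sturm's principle \cite{Ang}, see also \cite{DGM,Nad}, if the difference of two solutions is nonnegative on the part of the parabolic boundary to the left of some point of the initial line, and nonpositive on the rest, then the first solution is steeper than the second at all later times. Consequently, for every entire solution $W$ and all $t>0$, $s\in\R$:
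\begin{equation}\label{sturm}
u^y(t,\cdot)\ \hbox{ is steeper than }W(s,\cdot),\quad\hbox{and so is }\ v^{y,b}(t,\cdot)\ \hbox{ if }\ W(\cdot,y)\le b.
\end{equation}

The next notion is a variant of the critical traveling waves of \cite{Nad}, and the uniqueness argument that follows is the one used in \cite{DGM,Nad}.

\begin{definition}
A {\em leading wave} is an entire solution $U\not\equiv0$, nondecreasing in $t$ and converging pointwise to $0$ as $t\to-\infty$, such that $U(t,\cdot)$ is steeper than $W(s,\cdot)$ for every entire solution $W$ and all $t,s\in\R$.
\end{definition}

By \eqref{harnack}, a leading wave satisfies $U>0$ and $\partial_tU>0$. It increases, locally uniformly, to a steady state $p>0$.

\begin{lemma}\label{lem:unique}
Let $W_1,W_2$ be entire solutions, each steeper than the other at every time. If they agree at one point, they coincide. In particular, there is at most one leading wave up to time translations.
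\end{lemma}

\begin{proof}
At each time, $W_1-W_2$ does not change sign. If it vanishes at $(t_0,x_0)$, the strong maximum principle forces it to vanish identically for $t<t_0$, and hence for all $t$. Two leading waves both take all small positive values at $x=0$, so they agree at a point after a time translation.
\end{proof}

We end with the fact announced in the outline.

\begin{lemma}\label{lem:times}
Given $\eta>0$ and $L\ge1$, there is $N$ with the following property. Let $I$ be an interval of length $2L$, and let $W$ be a solution with $\partial_tW>0$, defined for $t>s-1$ on the unit neighborhood of $I$. If $\partial_tW(s,\cdot)\ge e^{-D}$ on $I$, with $D\ge0$, then
\[
\Big|\Big\{t\ge s+N(1+D)\ :\ \Lambda\big(I,\partial_uf(\cdot,W(t,\cdot))\big)>\eta\Big\}\Big|\le N.
\]
\end{lemma}

\begin{proof}
Choose $\delta$ with $\varpi(2\delta)\le\eta/2$. Set $t_0:=s$, let $t_{i+1}\le+\infty$ be the first time at which $\max_{\overline I}(W(t,\cdot)-W(t_i,\cdot))=\delta$, and put $J_i:=[t_i,t_{i+1})$. Since $W$ is Lipschitz in $x$, the integral $\int_IW$ increases by a definite amount on each bounded $J_i$. So the number of these intervals is bounded in terms of $\eta$ and $L$.

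Suppose that the eigenvalue exceeds $\eta$ at some time in $J_i$, and let $\zeta$ be the corresponding normalized maximizer. Put $\phi:=\partial_tW$ and $G(t):=\int_I\zeta^2a^{-1}\log\phi\,dx$. Then $G\le C$. Integrating by parts and completing the square, we get
\[
G'=\int_I\Big(\zeta^2\frac{\partial^2_{xx}\phi}{\phi}+\frac{\partial_uf(x,W)\zeta^2}{a}\Big)dx\ge\int_I\Big(\frac{\partial_uf(x,W)\zeta^2}{a}-(\zeta')^2\Big)dx\ge\frac\eta2
\]
on $J_i$, and also on $J_{i-1}$ if $i\ge1$. In particular $J_i$ is bounded. If $i=0$, we get $|J_0|\le2(C+D)/\eta$. If $i\ge1$ and $|J_i|\ge1$, then \eqref{harnack} gives, for $t\in J_{i-1}$,
\[
\log\max_{\overline I}\phi(t,\cdot)\le C+G(t+1)\le C-\frac\eta2(t_{i+1}-t-1).
\]
Hence $\delta\le\int_{J_{i-1}}\max_{\overline I}\phi\,dt\le Ce^{-\eta|J_i|/2}$, which bounds $|J_i|$ in terms of $\eta$ and $L$.
\end{proof}

Applying the lemma to a leading wave, we see that its limit satisfies
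\begin{equation}\label{pstable}
\Lambda\big(I,\partial_uf(\cdot,p)\big)\le0\qquad\hbox{for every bounded interval $I$.}
\end{equation}

\section{About correctors and waves}\label{sec:waves}

As in \cite{D}, uniqueness gives both measurability and stationarity.

\begin{lemma}\label{lem:meas}
The event that a leading wave exists is measurable and invariant. On this event, the wave normalized by $U(0,0)=p(0)/2$ depends measurably on $\omega$, and $p$ is stationary.
\end{lemma}

\begin{proof}
With locally uniform convergence, the triples $(a,f,U)$ such that $(a,f)$ satisfies (A), (F) and $U$ is an entire solution form a compact metric space. So do the quadruples $(a,f,U,W)$ with two entire solutions. Those for which some $U(t,\cdot)$ fails to be steeper than some $W(s,\cdot)$ form an open set, whose projection is $\sigma$-compact. Hence the triples in which $U$ is a normalized leading wave form a Borel set. By Lemma \ref{lem:unique}, its projection on $(a,f)$ is injective. By the Lusin--Souslin theorem \cite[Theorem 15.1]{Kec}, this projection has a Borel image and a Borel inverse. Finally, $U(\cdot,\cdot+y,\omega)$ is a leading wave for $\tau_y\omega$, so it is a time translate of $U(\cdot,\cdot,\tau_y\omega)$.
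\end{proof}

We will use three standard consequences of stationarity and of the ergodic theorem.
\begin{itemize}
\item[(E1)] If $S(\omega)$ is almost surely a half-line or $\R$, and $S(\tau_x\omega)=S(\omega)-x$, then $S=\R$ almost surely. Indeed, a finite endpoint would have a translation invariant law.
\item[(E2)] If $\P(A)>0$, then almost surely $\{x:\tau_x\omega\in A\}$ has positive density. Hence it meets $[x,x+o(x)]$ as $x\to+\infty$.
\item[(E3)] If $\sigma$ has stationary increments, and either $\sigma$ is nondecreasing or $\sup_{[0,1]}|\sigma-\sigma(0)|$ is integrable, then $\sigma(x)/x\to\E[\sigma(1)-\sigma(0)]$ almost surely as $x\to\pm\infty$.
\end{itemize}

\begin{remark}\label{rem:points}
Suppose that \eqref{wave} and (b) hold with some speed $c$ in place of $c^*$. Fix $\eps_0>0$ with $\P(U(0,0)\ge\eps_0)>0$. By (E2), for every $c'\in(0,c)$ there are points $x_t=c't+o(t)$ with $U(\sigma(x_t),x_t)\ge\eps_0$. By (b), $\uv^y(t,x_t)\ge\eps_0$ for all large $t$.
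\end{remark}

Let us set $r(x,\omega):=\partial_uf(x,0,\omega)$. We say that $0$ is {\em unstable} if there are $L\ge1$ and $\gamma>0$ such that $\Lambda((-L,L),r)\ge2\gamma$ with positive probability. Otherwise, almost surely $\Lambda(I,r)\le0$ for every bounded interval $I$, and we say that $0$ is {\em weakly stable}.

In the latter case we need correctors for the Hamilton--Jacobi equation obtained by linearizing \eqref{eq} at $0$ and taking logarithms. They are classical in the KPP theory \cite{GF,BN}, and correspond to one of the two branches in \cite[Section 4]{D}. What matters here is that $\mu(\gamma)/\gamma\to+\infty$ as $\gamma\to0^+$.

\begin{prop}\label{prop:corr}
Let $0$ be weakly stable. For every $\gamma>0$ there is almost surely a positive solution $\psi_\gamma$ of $a\psi''+r\psi=\gamma\psi$ such that $g_\gamma:=-\psi_\gamma'/\psi_\gamma$ is bounded and stationary. The function $\mu(\gamma):=\E[g_\gamma(0)]$ is strictly increasing, $\mu(\gamma)\ge\sqrt\gamma$, and
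\[
\log\psi_\gamma(x)=-\mu(\gamma)x+o(|x|)\qquad\hbox{as $|x|\to+\infty$.}
\]
\end{prop}

\begin{proof}
The solution with $\psi(R)=0$ and $\psi'(R)=-1$ is positive on $(-\infty,R)$, since otherwise some interval would have principal eigenvalue $\gamma>0$. So $g^R:=-\psi'/\psi$ solves
\[
g'=g^2-(\gamma-r)/a
\]
on $(-\infty,R)$ and tends to $+\infty$ at $R$. Let $K^2:=(\gamma+\kappa)/a_0$. A solution of this ODE that gets below $-K$ blows up to the left, and one that gets above $K$ blows up to the right. Thus $g^R\ge-K$. Since graphs do not cross, $g^R$ decreases as $R\to+\infty$ to a global solution $g_\gamma$, and $|g_\gamma|\le K$. By construction $g_\gamma$ is measurable and stationary.

Let $0<\gamma'<\gamma$. The function $g^R-g_{\gamma'}$ is positive near $R$ and has negative derivative at each of its zeros, so it is positive on $(-\infty,R)$. Hence $k:=g_\gamma-g_{\gamma'}\ge0$. It satisfies
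\[
k'=(g_\gamma+g_{\gamma'})k-(\gamma-\gamma')/a\le2Kk-(\gamma-\gamma'),
\]
so $k\ge(\gamma-\gamma')/(2K)$, or else $k$ would become negative. In particular $\mu(\gamma)>\mu(\gamma')$. Since $\log k$ is bounded and stationary, $\E[k'/k]=0$. By Jensen's inequality,
\[
\mu(\gamma)+\mu(\gamma')=(\gamma-\gamma')\,\E\Big[\frac1{ak}\Big]\ge\frac{\gamma-\gamma'}{\mu(\gamma)-\mu(\gamma')}.
\]
Therefore $\mu(\gamma)>0$ and $\mu(\gamma)^2\ge\gamma-\gamma'$. We let $\gamma'\to0^+$. The last assertion is the ergodic theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:half} when $0$ is unstable]
Call $z$ {\em active} if $\Lambda((z-L,z+L),r)\ge2\gamma$, and let $x^\sharp$ be the first active point in $[x,+\infty)$. By (E2), $x^\sharp=x+o(x)$. By (E3), the increment $1^\sharp-0^\sharp$ is integrable.\smallskip

{\em Step 1. Active points are ignited quickly.} We claim that there are $\ell\in(0,1)$ and $C$ with the following property. Let $u$ be a solution in $(s-1,+\infty)\times(y,+\infty)$, let $x\ge y+1$, and let $z\ge y+L+1$ be active. Then
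\begin{equation}\label{ignite}
u(s,x)\ge\eps>0\quad\Longrightarrow\quad u(t,z)>\ell\quad\hbox{for all }\ t\ge s+C(1+|x-z|+|\log\eps|).
\end{equation}
Indeed, pick $\delta$ with $\varpi(\delta)\le\gamma$, and let $\phi$ be the principal eigenfunction on $(z-L,z+L)$ with $\max\phi=1$. For every $\eps'>0$, the function $\min\{\delta,\eps'e^{\gamma t}\}\phi$ is a subsolution there. By \eqref{harnack}, we have $u\ge\eps e^{-C(1+|x-z|)}$ on this interval at time $s+1+|x-z|$. So $u\ge\delta\phi$ after a further time $C(1+|x-z|+|\log\eps|)$. One more application of \eqref{harnack} gives \eqref{ignite}.\smallskip

{\em Step 2. The wave.} For $x-y$ larger than a suitable constant, let $T^y(x)$ be the time at which $\ov^y(\cdot,x^\sharp)$ equals $\ell$. By \eqref{finite} and \eqref{ignite}, it is well defined and
\begin{equation}\label{dom}
T^y(x)\ge\frac{x-y+\log\ell}{\kappa+1},\qquad|T^y(x)-T^y(x')|\le C(1+|x^\sharp-x'^\sharp|).
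\end{equation}
Let $W$ be a limit point of $\ov^y(T^y(0)+\cdot,\cdot)$ as $y\to-\infty$. It is an entire solution, nondecreasing in time, with $W(0,0^\sharp)=\ell$. By \eqref{sturm}, it is steeper than every entire solution. Its limit as $t\to-\infty$ is a steady state not exceeding $\ell$ at $0^\sharp$, which vanishes identically by \eqref{ignite}. So $W$ is the leading wave $U$, normalized by $U(0,0^\sharp)=\ell$, and the whole family converges.

Define $\sigma(x)$ by $U(\sigma(x),x^\sharp)=\ell$, which is possible by \eqref{ignite}. Uniqueness gives the identity in \eqref{wave}. Since $\partial_tU>0$, we have $T^y(x)-T^y(0)\to\sigma(x)$ as $y\to-\infty$. By \eqref{dom} and (E3), $\sigma(x)/x\to\beta:=\E[\sigma(1)]$.\smallskip

{\em Step 3. The speed.} We use the argument of Maker's ergodic theorem. For large $k$, put $\Delta_k:=T^{-k}(1)-T^{-k}(0)$, so that $T^0(k+1)-T^0(k)=\Delta_k\circ\tau_k$. By Step 2 and \eqref{dom}, the functions $D_K:=\sup_{k\ge K}|\Delta_k-\sigma(1)|$ are integrable and decrease to $0$. Denoting by $\mathcal I$ the $\sigma$-algebra of $\tau_1$-invariant sets, we get
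\[
\limsup_{n\to+\infty}\frac{|T^0(n)-\sigma(n)|}{n}\le\E[D_K\,|\,\mathcal I]\to0\qquad\hbox{as $K\to+\infty$.}
\]
With \eqref{dom}, this gives $T^0(x)/x\to\beta$ and $\beta\ge1/(\kappa+1)$. We set $c^*:=1/\beta$.

Steps 2 and 3 apply equally to the hitting times $\underline T^y(x)$ of $\uv^y$. The only change is in the identification of a limit point $W$. It is steeper than $U$ by \eqref{sturm}, because $U\le p$, and $U$ is steeper than $W$. So $W=U$ by Lemma \ref{lem:unique}, and $\underline T^0(x)/x\to1/c^*$.\smallskip

{\em Step 4. Conclusion.} By stationarity and monotonicity in $y$, it is enough to take $y=0$. If $\ov^0(t,x)\ge\eps$ with $x\ge ct$ along a sequence $t\to+\infty$, then \eqref{ignite} gives $T^0(x)\le x/c+o(x)$, so $c\le c^*$. This proves (a).

Let $\lambda<\lambda'<1$ and $x:=\lambda'c^*t$. For large $t$ we have $\underline T^0(x)<t$ and $\sigma(x)\ge\lambda t$. Thus $\uv^0(t,x^\sharp)>\ell=U(\sigma(x),x^\sharp)$, and \eqref{sturm} yields $\uv^0(t,\cdot)\ge U(\sigma(x),\cdot)\ge U(\lambda t,\cdot)$ on $[0,x^\sharp]$. This proves (b).

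In the same way, for each fixed $x$ and all large $t$, \eqref{ignite} and \eqref{sturm} give $u^0(t,\cdot)\ge U(\sigma(x),\cdot)$ on $(-\infty,x^\sharp]$. Letting $x\to+\infty$, we get (c).
\end{proof}

From now on, $\chi:\R\to[0,1]$ is a fixed smooth function with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,+\infty)$.

\begin{proof}[Proof of Theorem \ref{thm:half} when $0$ is weakly stable]
For $\delta\in(0,1)$ and $x\ge y$, set
\[
T^y_\delta(x):=\inf\Big\{t>0:\ \sup_{x'\ge x}\ov^y(t,x')\ge\delta\Big\}\in[0,+\infty],\qquad c_\delta:=\limsup_{x\to+\infty}\frac{x}{T^y_\delta(x)}.
\]
The function $T_\delta^y$ is nondecreasing and vanishes at $x=y$. The quantity $c_\delta$ is monotone in $y$ and its law does not depend on $y$. So it is independent of $y$, and hence deterministic. It is nonincreasing in $\delta$, and at most $\kappa+1$ by \eqref{finite}. We put $c^*:=\sup_\delta c_\delta$. Then (a) holds by definition.

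Assume that $c^*>0$, and let $\gamma:=(c^*/8)^2$. By Proposition \ref{prop:corr},
\begin{equation}\label{rates}
c\,\mu(2\gamma)>c\,\mu(\gamma)\ge4\gamma\qquad\hbox{for every $c\ge c^*/2$.}
\end{equation}
Take $\delta$ so small that $\varpi(\delta)\le\gamma$ and $c_\delta>c^*/2$. Let $c^*/2<c'<c''<c_\delta$, and drop $\delta$ from $T^y_\delta$.\smallskip

{\em Step 1. Points with a fast past.} Let $A_m$ be the event that, for some integer $y\le-m$,
\begin{equation}\label{pliss}
T^y(0)<+\infty\qquad\hbox{and}\qquad T^y(0)-T^y(j)\le|j|/c'\quad\hbox{for }j=y,\dots,0.
\end{equation}
We argue as in Pliss' lemma. Almost surely, $T^0(n)\le n/c''$ for infinitely many integers $n$. The sequence $S_k:=k/c'-T^0(k)$ starts from $0$ and increases by at most $1/c'$ at each step. So, for such an $n$, at least $c'S_n\ge(1-c'/c'')n$ indices $k\le n$ satisfy $S_k=\max_{j\le k}S_j$. Each such $k\ge m$ has $\tau_k\omega\in A_m$. The ergodic theorem gives $\P(A_m)\ge1-c'/c''$. Since the sets $A_m$ decrease, $A:=\bigcap_mA_m$ has positive probability.\smallskip

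{\em Step 2. The wave.} Let $\omega\in A$, and let $y_n\to-\infty$ satisfy \eqref{pliss}. Put $T_n:=T^{y_n}(0)$ and $W_n:=\ov^{y_n}(T_n+\cdot,\cdot)$. By \eqref{finite}, $T_n\to+\infty$. Taking $j=\lceil c't\rceil$ in \eqref{pliss}, we find
\begin{equation}\label{region}
W_n(t,x)\le\delta\qquad\hbox{for }\ -T_n\le t\le0,\quad x\ge c't+1.
\end{equation}
In this region $W_n$ vanishes at the initial time and is a subsolution of
\begin{equation}\label{lin}
\partial_tz=a\partial^2_{xx}z+(r+\gamma)z.
\end{equation}
The function $e^{3\gamma t}\psi_{2\gamma}(x)$ solves \eqref{lin}. By \eqref{rates}, it is bounded away from $0$ on the half-line $\{x=c't+1,\ t\le0\}$. Hence $W_n\le Be^{3\gamma t}\psi_{2\gamma}(x)$ in the region, with $B$ independent of $n$. In particular, the value $\max_{x\ge0}W_n(0,x)=\delta$ is attained in a fixed compact set. Therefore any limit point $U$ of $(W_n)$ is nonzero and tends to $0$ as $t\to-\infty$. By \eqref{sturm}, it is a leading wave. Set
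\[
\sigma_\delta(x):=\inf\Big\{t\in\R:\ \sup_{x'\ge x}U(t,x')\ge\delta\Big\}.
\]
We have $U(0,\cdot)\le C\psi_{2\gamma}$ on $\R$, so comparison gives
\begin{equation}\label{tail}
U(t,x)\le Ce^{(2\kappa+2\gamma)t}\psi_{2\gamma}(x)\qquad\hbox{for $t\ge0$, $x\in\R$.}
\end{equation}
By \eqref{region} and $\partial_tU>0$, we have $(x-1)/c'\le\sigma_\delta(x)\le0$ for $x\le0$. Consequently,
\begin{equation}\label{back}
\sigma_\delta(x)\hbox{ is finite near $-\infty$}\qquad\hbox{and}\qquad\limsup_{x\to-\infty}\sigma_\delta(x)/x\le1/c'.
\end{equation}
The existence of a leading wave satisfying \eqref{back}, and \eqref{tail} for some $C$, is an invariant event. It contains $A$, so it has probability $1$.

The nondecreasing function $\sigma_\delta$ is finite everywhere by (E1), and it has stationary increments by uniqueness. By (E3), $\sigma_\delta(x)/x$ tends to a constant $\beta$ as $x\to\pm\infty$. We have $\beta>0$ by \eqref{tail}, and $\beta\le1/c'$ by \eqref{back}. For two admissible levels, $\sigma_\delta-\sigma_{\delta'}$ is stationary, so $\beta$ does not depend on $\delta$. Letting $c'\to c_\delta$ and then $\delta\to0^+$, we obtain
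\[
c:=1/\beta\ge c^*.
\]
We now fix $\delta$, write $\sigma:=\sigma_\delta$, and normalize $U$ by $\sigma(0)=0$. Then \eqref{wave} holds with $c$ in place of $c^*$.\smallskip

{\em Step 3. Cutting off the tail.} For $\lambda\in(1/2,1)$, define
\[
w(t,x):=U(\lambda t,x)-z(t,x),\qquad z(t,x):=\chi(x-ct)\,e^{2\gamma t}\psi_\gamma(x).
\]
For large $t$ we have $\sigma(ct)>\lambda t$, so $U(\lambda t,\cdot)\le\delta$ on the support of $z(t,\cdot)$. Where $w>0$, it follows that $f(x,w+z)-f(x,w)\le(r+\gamma)z$. Since $e^{2\gamma t}\psi_\gamma$ solves \eqref{lin} and $g_\gamma$ is bounded, we get from \eqref{rates}, for large $t$ and where $w>0$,
\begin{equation}\label{Nw}
\NN[w]\le-(1-\lambda)(\partial_tU)(\lambda t,x)+e^{-\gamma t}\,\1_{[0,1]}(x-ct).
\end{equation}
By \eqref{wave} and (E2), there are a constant $\eps_1>0$ and points $x_t=(2\lambda-1)ct+o(t)$ such that $\partial_tU(\sigma(x_t),x_t)\ge\eps_1$. Here $\lambda t-\sigma(x_t)=(1-\lambda)t+o(t)$ and $ct-x_t=2(1-\lambda)ct+o(t)$. So \eqref{harnack} gives
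\[
(\partial_tU)(\lambda t,x)\ge e^{-C(1-\lambda)t}\qquad\hbox{for $0\le x-ct\le1$ and large $t$,}
\]
with $C$ independent of $\lambda$. Take $\lambda$ so close to $1$ that $C(1-\lambda)<\gamma$. By \eqref{Nw}, there is $t_1$ such that $\NN[w]\le0$ on $\{w>0\}$ for $t\ge t_1$.

By \eqref{tail} and $\mu(2\gamma)>\mu(\gamma)$, we have $w(t_1,\cdot)\le0$ on some half-line $[y_0,+\infty)$. Moreover $w\le p$. Hence, for every $y\ge y_0$, both $\uv^y(t,\cdot)$ and $u^y(t,\cdot)$ lie above $w(t_1+t,\cdot)$.

Consider the set of $y$ for which (c) holds and (b) holds, with $c$ in place of $c^*$, for all parameters smaller than $\lambda$. We have just shown that it contains $[y_0,+\infty)$. By monotonicity in $y$ it is a half-line or $\R$, and it satisfies the hypothesis of (E1). So it is $\R$ almost surely. Letting $\lambda\to1$ along a sequence, we obtain (c), and (b) with the speed $c$. Finally, Remark \ref{rem:points} and (a) give $c\le c^*$. Thus $c=c^*$.
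\end{proof}

\section{The homogenization result}\label{sec:hom}

Until the end of the proof of Proposition \ref{prop:robust}, we assume that $c^*>0$. We fix $\omega$ in a set of probability $1$, we fix $y\in\R$, and we write $V:=\uv^{y-1}$.

\begin{lemma}\label{lem:margin}
For every $\eta>0$ there is $\eps>0$ such that $\partial_tV(t,x)\ge e^{-\eta t}$ whenever $t$ is large and $|x-c^*t|\le\eps t$.
\end{lemma}

\begin{proof}
Let $\eps<1/4$. By Remark \ref{rem:points}, there is $x'=(1-2\eps)c^*t+o(t)$ with $V((1-\eps)t,x')\ge\eps_0$. By (a), $V((1-3\eps)t,x')\to0$. So $\partial_tV(s,x')\ge\eps_0/(2t)$ for some $s$ with $\eps t\le t-s\le3\eps t$. By \eqref{harnack}, $\partial_tV(t,x)\ge e^{-C\eps t}$ for large $t$, with $C$ independent of $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:robust}]
Set $\nu:=c^*/8$ and $\eta:=\nu^2/4$. Choose $L\ge1$ and $\delta>0$ with $\pi^2/(4L^2)\le\eta$ and $\varpi(\delta)\le\eta$. By Lemma \ref{lem:margin}, we can take $\lambda<1$ so close to $1$ that $c_1:=\lambda^2c^*>\max\{c,c^*/2\}$ and
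\begin{equation}\label{margin}
(\partial_tV)(\lambda t,x)\ge e^{-\eta t}\qquad\hbox{for $|x-c_1t|\le2$ and large $t$.}
\end{equation}
The function $W(t,x):=V(\lambda t,x)\le p(x)$ satisfies $\NN[W]=-(1-\lambda)(\partial_tV)(\lambda t,x)<0$.\smallskip

{\em Step 1. Bad blocks are rare.} Let $I_j:=((j-1)L,(j+1)L)$, and fix $j_0\ge2$ with $I_{j_0}\subset(y+1,+\infty)$. For $j\ge j_0$, put
\[
s_j:=(j-1)L/c_1,\qquad d_j:=\sup_{I_j}\big(p-W(s_j,\cdot)\big).
\]
Thus $s_j$ is the time at which the line $x=c_1t$ enters $I_j$. Since $c_1<\lambda c^*$, item (b) shows that, for every $M$ and all large $j$, we have $W(s_j,\cdot)\ge U(\sigma(jL)+M,\cdot)$ on $I_j$. By \eqref{wave}, this gives $d_j\le D_M\circ\tau_{jL}$, where $D_M:=\max_{[-L,L]}(p-U(M,\cdot))$ decreases to $0$ as $M\to+\infty$. By the ergodic theorem, outside a null set that depends only on $L$,
\begin{equation}\label{dj}
\sum_{j_0\le j\le n}d_j=o(n).
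\end{equation}
Call $j$ {\em bad} if $d_j>\delta$. There are $o(n)$ bad indices up to $n$.\smallskip

{\em Step 2. Unstable times are rare.} Put $Q(t,x):=\partial_uf(x,W(t,x))$ and
\[
E:=\big\{t>0:\ \Lambda(I_j,Q(t,\cdot))>\eta\ \hbox{ for some $j\ge j_0$ with $s_j\le t$}\big\}.
\]
By \eqref{pstable}, only bad indices contribute to $E$. By Lemma \ref{lem:times}, each of them contributes a set of finite measure. For large $j$, we apply that lemma to $V$ on $I_j$ with $s=jL/c^*$. By Lemma \ref{lem:margin} we can take $D=o(j)$, so that $s+N(1+D)\le\lambda s_j$. Hence each large bad index contributes at most $N/\lambda$, and
\begin{equation}\label{E}
|E\cap[0,t]|=o(t).
\end{equation}

{\em Step 3. The deficit behind the front.} Let $t_1$ be large, to be fixed below, and set
\[
b:=W(t_1,y)<p(y),\qquad v:=v^{y,b}.
\]
By comparison, $v\ge W$ on $[0,t_1]\times[y,+\infty)$. Let $t^*\in[t_1,+\infty]$ be the supremum of the times up to which $v\ge W$ holds on $\{x\ge\max\{y,c_1t\}\}$. Our goal is to show that $t^*=+\infty$. In what follows $t_1\le t\le t^*$, and neither the constants nor the terms $o(t)$ depend on $t_1$.

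Since $v$ and $W$ increase in time, for $x\in I_j$ with $x\le c_1t$ we have
\begin{equation}\label{frozen}
v(t,x)\ge v(x/c_1,x)\ge W(x/c_1,x)\ge p(x)-d_j.
\end{equation}
So $z:=(W-v)^+$ vanishes for $x\ge c_1t$, and it can exceed $\delta$ in $I_j$ only if $j$ is bad. On $\{z>0\}$,
\[
\partial_tz\le a\partial^2_{xx}z+(Q+\eta)z+2\kappa\1_{\{z>\delta\}}.
\]
Let $\zeta:=e^{\nu x}z$ and $Z(t):=\int\zeta^2a^{-1}dx$, where integrals are taken over $(y+1,+\infty)$. Multiplying by $e^{2\nu x}z/a$ and integrating by parts, we get
\[
\frac12Z'\le\int\Big(\frac{Q\zeta^2}{a}-(\partial_x\zeta)^2\Big)dx+(\nu^2+\eta)Z+C\int_{\{z>\delta\}}e^{2\nu x}dx+C.
\]
We localize the first integral by the IMS formula. The functions $\chi_j(x):=\cos(\pi(x-jL)/(2L))\1_{I_j}(x)$, for $j\in\Z$, satisfy $\sum_j\chi_j^2=1$ and $\sum_j(\chi_j')^2\le\eta$. So this integral is at most
\[
\sum_j\int\Big(\frac{Q(\chi_j\zeta)^2}{a}-\big(\partial_x(\chi_j\zeta)\big)^2\Big)dx+\eta Z\le\big(2\eta+\kappa\1_E(t)\big)Z+C.
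\]
Indeed, the indices $j<j_0$ contribute at most a constant, and those with $s_j>t$ contribute nothing.

Let $j(t)$ be the largest $j\ge j_0$ such that $z>\delta$ somewhere in $[t_1,t]\times I_j$, with $j(t):=j_0$ if there is none. We have shown that
\[
Z'\le2\big(\nu^2+3\eta+\kappa\1_E\big)Z+C_1e^{2\nu Lj(t)}.
\]
Put $\widehat Z:=Z+C_1e^{2\nu Lj(t)}/(2\eta)$. Between the jumps of $j(\cdot)$, we have $\widehat Z'\le2(\nu^2+4\eta+\kappa\1_E)\widehat Z$. At a jump to the value $j$, the function $z(t,\cdot)$ reaches $\delta$ in $\overline{I_j}$. Since it is Lipschitz, $e^{2\nu Lj}\le CZ(t)$, so $\widehat Z$ is multiplied by at most a constant. Each jump leads to a new bad index with $s_j\le t$, so there are $o(t)$ jumps up to time $t$. Since $Z(t_1)=0$, we conclude from \eqref{E} that
\[
Z(t)\le\exp\big(4\nu^2t+o(t)\big).
\]
The Lipschitz bound also gives $z(t,x)^3\le Ce^{-2\nu x}Z(t)$. As $c_1\ge4\nu$, we obtain, if $t_1$ is large,
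\begin{equation}\label{deficit}
z(t,c_1t-2)\le e^{-\nu^2t}\qquad\hbox{for $t_1\le t\le t^*$.}
\end{equation}

{\em Step 4. Gluing.} Define
\[
w(t,x):=W(t,x)-e^{-\nu^2t}\chi(c_1t-1-x)\qquad\hbox{for $t\ge t_1$, $x\ge c_1t-2$.}
\]
By \eqref{margin} and $\eta<\nu^2$, we have $\NN[w]\le0$ on $\{w>0\}$ if $t_1$ is large. This fixes $t_1$. By \eqref{deficit} and the comparison principle, $v\ge w$ up to time $t^*$. In particular, $v\ge W$ for $x\ge c_1t-1$.

Suppose that $t^*<+\infty$, and put $x^*:=c_1t^*$. Then $v\ge W$ in a backward neighborhood of $(t^*,x^*)$. Since $\NN[W]<0$, the inequality is strict at this point, so it persists at $x=x^*$ for a short time. By comparison on $[x^*,+\infty)$, this contradicts the definition of $t^*$. Hence $t^*=+\infty$. The assertion now follows from \eqref{frozen} and \eqref{dj}.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:hom}]
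We first show that $c^*>0$ implies $p\equiv1$. By the strong maximum principle and ergodicity, either $p\equiv1$ or $p<1$ everywhere. Under (B), the second option is excluded by \eqref{pstable}.

Under (T), the constant $\theta$ is a solution, so $p$ is steeper than $\theta$. Being stationary, $p-\theta$ cannot change sign, since it would then do so infinitely often. Thus $p$ is concave or convex. As it is bounded, it equals a deterministic constant $s$ with $f(\cdot,s)\equiv0$. If $f\le0$ for $u\le s$, then $\uv^0(t,x)\le e^{\nu^2t-\nu x}$ for every $\nu>0$, contradicting Remark \ref{rem:points}. So $s>\theta$, and (T) gives $s=1$.

Item (ii) now follows from Theorem \ref{thm:main} applied to $u(t,x)$ and to $u(t,-x)$.

For (i), we also apply Theorem \ref{thm:main} to $1-u(t,-x)$. This function is front-like at time $0$ and solves an equation with reaction $\hat f(x,u):=-f(-x,1-u)$. Let $\hat c^*$ and $\hat p$ be the associated speed and state. Again $\hat c^*>0$ implies $\hat p\equiv1$. Indeed, $\hat f$ inherits (B), while under (T) it either satisfies (T) or is nonpositive, in which case $\hat c^*=0$ as above. The speeds $c^*$ and $\hat c^*$ are not both positive, for otherwise (c) would give both $u(t,0)\to1$ and $u(t,0)\to0$. Hence (i) holds with $\bar c:=c^*-\hat c^*$.
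\end{proof}

\section{A counterexample}\label{sec:counter}

This section is devoted to the proof of Theorem \ref{thm:counter}. We work with solutions taking values in $[-1,1]$ and with the initial datum $\1_{(-\infty,0]}-\1_{(0,+\infty)}$. The theorem follows by passing to $(1+u)/2$. A leading front raises $u$ from $-1$ towards $0$, but the level $0$ is approached slowly. A second front raises $u$ from $0$ to $1$. It meets rare obstacles, which it crosses only when the solution ahead of it is close enough to $0$.

\subsection{The medium}

Let $P(s):=s^{5/4}(1-s)$ and $f_0:=-PP'$ on $[0,1]$, and set $f_0:=0$ on $[-1,0]$. Let $\Phi:\R\to(0,1)$ solve $\Phi'=-P(\Phi)$ with $\Phi(0)=1/2$. Then $\Phi''+f_0(\Phi)=0$. Fix $\vartheta\in(0,1/8)$ such that
\begin{equation}\label{f0}
f_0'(s)\le-\sqrt s/2\qquad\hbox{on $[0,4\vartheta]\cup[1-4\vartheta,1]$,}
\end{equation}
and a function $\varrho\in C_c^\infty((0,1))$ with $0\le\varrho\le1$ and $\varrho=1$ on $[2\vartheta,1-2\vartheta]$.

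We will choose a sequence with $m_1=2^{-20}$ and $0<m_{k+1}\le2^{-20}m_k$. Let $(\mathsf m_i)_{i\in\Z}$ be i.i.d.\ marks, equal to $m_k$ with probability $m_k^{11/20}$ and to $1$ otherwise. Let $\varsigma$ be independent of them and uniform in $[0,1]$. On the cell $|\xi-\varsigma-i|\le1/2$, define
\[
h(\xi):=\mathsf m_i\cos^2\pi(\xi-\varsigma)+\sin^2\pi(\xi-\varsigma).
\]
Then $0<h\le1$, $h$ is uniformly $C^{1,1}$, and $|h'|\le2\pi\sqrt h$. The integral of $1/h$ over the $i$-th cell is $\mathsf m_i^{-1/2}$, whose mean $\beta$ is finite. We set
\[
f(x,s):=\begin{cases}s^4(1+s)&\hbox{for $s\in[-1,0]$,}\\ f_0(s)+\varrho(s)\,h\big(x-\Phi^{-1}(s)\big)&\hbox{for $s\in[0,1]$.}\end{cases}
\]
This reaction is stationary and ergodic. After rescaling it satisfies (F), with constants that do not depend on $(m_k)$.

\subsection{Times at which the second front is late}

Let $\xi_0\ge m^{-1/2}$ be the center of a cell with a small mark $m$. Let $\Psi$ solve
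\[
\Psi'=-\Big(P(\Psi)^2+m+4m\int_\Psi^1\varrho\Big)^{1/2},\qquad\Psi(\xi_0)=1/2.
\]
It decreases from $1$ to $0$ on an interval $[x_-,x_+]$ of length at most $m^{-1/2}$, so $x_-\ge0$. Moreover $|\Psi'(x_+)|\le3\sqrt m$ and $\Psi''+f_0(\Psi)+2m\varrho(\Psi)=0$. On the support of $\varrho$ we have $|\Psi^{-1}-\xi_0-\Phi^{-1}|\le Cm$. Hence $h(x-\Phi^{-1}(\Psi(x)))\le2m$ wherever $\varrho(\Psi(x))>0$, and $\Psi$ is a supersolution.

Define $q$ by $q^{5/3}=3e^2\sqrt m$. Extend $\Psi$ by $1$ to the left of $x_-$, by
\[
-q^{2/3}e^{-2q^2t}\sin\big(q(x-x_+)\big)\qquad\hbox{on $[x_+,x_++\pi/q]$,}
\]
and by $0$ further to the right. The piece $\bar w$ just displayed satisfies $\partial_t\bar w-\partial^2_{xx}\bar w=q^2|\bar w|\ge\bar w^4\ge f(x,\bar w)$. For $t\le q^{-2}$, the slope jumps downwards at all three junctions. So the extension is a supersolution, and it lies above the initial datum. Therefore
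\[
u(t,x)\le0\qquad\hbox{for }\ x\ge\xi_0+m^{-1/2},\quad t\le q^{-2}=(3e^2)^{-6/5}m^{-3/5}.
\]
Since $11/20<4/7$, the Borel--Cantelli lemma shows that almost surely, for all large $k$, some cell with mark $m_k$ has its center in $[m_k^{-1/2},m_k^{-4/7}]$. Set $t_k:=(3e^2)^{-6/5}m_k^{-3/5}$. Since $4/7<3/5$, we obtain $u(t,x)\le0$ for $t\le t_k$ and $x\ge2m_k^{-4/7}=o(t_k)$. This is the first inequality in Theorem \ref{thm:counter}.

\subsection{Times at which it is not}

We use a subsolution of Fife--McLeod type \cite{FM}. For a small constant $\eps\le\vartheta$, let $\dot\xi=\eps^2h(\xi)$ and
\[
w(t,x):=\Phi(x-\xi(t))-\rho(t),\qquad\rho:=\eps h(\xi).
\]
We claim that $\NN[w]\le0$ wherever $\Phi=\Phi(x-\xi(t))\ge\rho/2$, provided $\eps$ is smaller than a constant independent of the marks. Indeed, $\dot\xi=\eps\rho$ and $|\dot\rho|\le2\pi(\eps\rho)^{3/2}$, so at such points
\[
\NN[w]=\eps\rho P(\Phi)-\dot\rho+f_0(\Phi)-f(x,w)\le C\eps\rho\sqrt\Phi+f_0(\Phi)-f(x,w).
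\]
If $\Phi\le3\vartheta$ or $\Phi\ge1-3\vartheta$, then $f\ge f_0$ and \eqref{f0} give
\[
f_0(\Phi)-f(x,w)\le\int_{\Phi-\rho/4}^{\Phi}f_0'\le-\frac\rho8\sqrt{\Phi/2}.
\]
Otherwise $\varrho(w)=1$ and $|x-\Phi^{-1}(w)-\xi|\le C\rho$, so that $\NN[w]\le C\rho-h(\xi)=(C\eps-1)h(\xi)$. The claim follows in both cases, and we fix $\eps$ accordingly.

The solution $u$ lies above the solution of $\partial_tu=\partial^2_{xx}u+u^4(1+u)$ with initial datum $-\1_{(0,+\infty)}$. The latter is deterministic and nonincreasing in $x$, and the state $0$ spreads in it with speed $2$, see \cite{AW}. Hence, given $m_k$, there is a deterministic $T_k\ge1$ such that
\begin{equation}\label{background}
u(t,x)\ge-\eps m_k/2\qquad\hbox{for $t\ge T_k$, $x\le t$.}
\end{equation}
By comparison we also have $1-u(t,x)\le2e^{Ct+x}$. So we can pick a deterministic $R_k\ge1$ such that $\Phi(R_k)\le\eps m_k/2$ and, for every $x$,
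\begin{equation}\label{start}
\hbox{either}\quad\Phi(x+R_k)\le\eps m_k/2\qquad\hbox{or}\quad u(T_k,x)\ge1-\eps m_k.
\end{equation}
The numbers $T_k$ and $R_k$ depend only on $m_k$. We define recursively
\[
s_k:=k(T_k+R_k),\qquad m_{k+1}:=2^{-20}\min\{m_k,(2^ks_k)^{-2}\}.
\]
Then $s_k\sum_{j>k}m_j^{11/20}\le2^{-k}$. By the Borel--Cantelli lemma, almost surely $h\ge m_k$ on $[-s_k,s_k]$ for all large $k$.

For such a $k$, take $\xi(T_k)=-R_k$. For $T_k\le t\le s_k$ we have $|\xi(t)|\le s_k$, hence $\rho\ge\eps m_k$, and also $t-\xi(t)\ge R_k$. We compare $w$ with $u$ in $\{T_k\le t\le s_k,\ x\le t\}$. By \eqref{background}, $w\le u$ wherever $\Phi\le\rho/2$, and this includes the lateral boundary. By \eqref{start}, $w\le u$ at time $T_k$. By the claim, $w\le u$ in the whole region. In particular,
\[
u(t,x)\ge1/2-\eps\ge1/4\qquad\hbox{for $T_k\le t\le s_k$, $x\le\xi(t)$.}
\]
Finally, $\int_{-R_k}^{\xi(t)}h^{-1}=\eps^2(t-T_k)$ and $T_k+R_k=o(s_k)$. By the law of large numbers, $\xi(s_kt)/s_k\to\eps^2t/\beta$ for every $t\in(0,1]$. This gives the second inequality in Theorem \ref{thm:counter}, with $c:=\eps^2/\beta$. \qed

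\end{document}
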